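\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb{R}^{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[The Lazer--McKenna problem with signed measures]{The Lazer--McKenna problem with signed measures and the dimension of harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singular problem
$$
\begin{cases}
\displaystyle -\Delta u=\frac{\mu-g}{u^{\gamma}} & \text{in }\Omega\subset\rn,\\
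u=0 & \text{on }\partial\Omega,
\end{cases}
$$
where $\mu\ge0$ is a diffuse measure and $g\ge0$ is compactly supported and small in $L^m(\Omega)$, $N/2<m\le\infty$. We prove that uniqueness, local positivity and the Harnack inequality hold for distributional solutions if and only if
$$
\gamma<\Big(1-\frac1m\Big)\frac{N-d_N}{d_N-N+2},
$$
where $d_N$ is the largest Hausdorff dimension of harmonic measure in $\rn$. The same threshold, with $m=\infty$, decides whether all distributional solutions of $\Delta u=u^{-\gamma}\chi_{\{u>0\}}$ are continuous. It equals $1$ in the plane, and lies strictly between $0$ and $1$ if $N\ge3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the singular Dirichlet problem
\begin{equation}\label{P}
\begin{cases}
\displaystyle -\Delta u=\frac{\mu-g}{u^{\gamma}} & \text{in }\Omega,\\
u=0 & \text{on }\partial\Omega,\\
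u\ge0 & \text{in }\Omega.
\end{cases}
\end{equation}
Here $\Omega\subset\rn$, $N\ge2$, is a bounded connected open set and $\gamma>0$. The datum is a signed measure: $\mu$ is a nonnegative measure which does not charge sets of zero capacity, and $g$ is a nonnegative function.

The case $g=0$ is well understood. Smooth data were treated in \cite{crt,lm}, Lebesgue data in \cite{bo}, and diffuse measures by Orsina and Petitta \cite{op}, who also proved uniqueness for $\gamma\ge1$. Existence and uniqueness are now known for every $\gamma>0$; see \cite{kl,olpe}, as well as \cite{ddo} for nonlinear operators and the survey \cite{survey}. The theory rests on the bound
\begin{equation}\label{lower}
u\ge c_K>0\quad\text{on every compact set }K\subset\Omega,
\end{equation}
which holds because solutions are superharmonic.

This reason disappears as soon as $g\not\equiv0$. Positive solutions can still be constructed when the negative part of the datum is small (see \cite{gk}). To decide whether there are other solutions, one has to understand the local equation
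\begin{equation}\label{AP}
\Delta u=g\,u^{-\gamma}\chi_{\{u>0\}},\qquad u\ge0 .
\end{equation}
For $g=1$ and $\gamma<1$ this is the Alt--Phillips equation \cite{ap}. Its optimal regularity is known for minimizers \cite{ph,gg} and for maximal solutions \cite{dm}. For $\gamma>1$ it models thin films and electrostatic membranes, and there are sharp estimates for limits of classical solutions and for stationary solutions \cite{dww,wz}. Each of these results uses something more than the equation. For arbitrary distributional solutions, which are the natural ones when the data are measures, the results we know of only bound the size of the zero set \cite{dpp}.

We determine exactly when the theory survives a negative part in the datum. Let $d_N$ be the supremum of the Hausdorff dimensions of harmonic measures in $\rn$, and set
\begin{equation}\label{gammaN}
\gamma_N=\frac{N-d_N}{d_N-N+2}.
\end{equation}
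Suppose for simplicity that $g$ is bounded. If $\gamma<\gamma_N$, then distributional solutions satisfy a weak Harnack inequality, those of \eqref{AP} have the optimal regularity $C^{1,\frac{1-\gamma}{1+\gamma}}$, and for small $g$ problem \eqref{P} has exactly one solution, which satisfies \eqref{lower}. If $\gamma\ge\gamma_N$ all of this fails, even for smooth $g$. Equation \eqref{AP} then has bounded $H^1$ solutions which are nontrivial and have essential infimum zero on every ball, and \eqref{P} has infinitely many solutions. For $g\in L^m(\Omega)$ the threshold is $(1-\frac1m)\gamma_N$. By the theorems of Jones and Wolff, Bourgain, and Wolff on harmonic measure,
$$
\gamma_2=1,\qquad 0<\gamma_N<1\quad\text{if }N\ge3 .
$$
So the value $\gamma=1$, which is suggested by one-dimensional solutions, is the correct threshold only in the plane.

Here is why harmonic measure appears. The natural size of a solution of \eqref{AP} at distance $r$ from a zero is $r^{2/(1+\gamma)}$. A solution which is much larger behaves like the Green function of the complement of its zero set, and its flux travels towards that set as harmonic measure does. Since $\Delta u$ is a function, all the flux has to be absorbed on the way by the term $u^{-\gamma}$. This is possible only if a Green function can decay like $r^{2/(1+\gamma)}$ at typical points for harmonic measure, that is, if $N-2+\frac2{1+\gamma}\le d_N$. The proof of regularity turns the definition of $d_N$ into an estimate with a power rate for all nonnegative subharmonic functions. The irregular solutions come from an iteration in the spirit of convex integration (see \cite{dls}), whose building block is made from an almost extremal harmonic measure. They may be compared with the everywhere discontinuous harmonic maps of Rivi\`ere \cite{ri}.

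Section \ref{s2} collects the potential theory we need. Section \ref{s3} contains the statements and the basic estimate. Regularity is proved in Section \ref{s4}, and irregular solutions are built in Section \ref{s5}. In Section \ref{s6} we return to problem \eqref{P}.

\section{Some facts on potentials and harmonic measure}\label{s2}

\subsection{Notation}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $r_k=2^{-k}$. The truncation at height $k$ is $T_k$, and $m'$ is the conjugate exponent of $m$. We denote by $\Gamma=\Gamma(|x|)$ the fundamental solution with $\Delta\Gamma=\delta_0$, which increases with $|x|$. The Riesz measure of a subharmonic function $U$ is $\nu_U=\Delta U$. Mollifiers are nonnegative and radial. The constants $c,C>0$ may change at each occurrence. We set
$$
h(s)=s^{-\gamma}\quad\text{if }s>0,\qquad h(0)=0 .
$$

For $\delta>0$ let $M_\delta(s,t)=\frac12(s+t+\psi(s-t))$, where $\psi$ is smooth, convex, and equal to $|s|$ for $|s|\ge\delta$. This regularized maximum equals $\max(s,t)$ if $|s-t|\ge\delta$, and
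$$
\max(s,t)\le M_\delta(s,t)\le\max(s,t+\delta).
$$
If $u,v\in C^1$ have locally integrable Laplacians, then so does $M_\delta(u,v)$, and by convexity $\Delta M_\delta(u,v)\ge\min(\Delta u,\Delta v)$.

\subsection{Diffuse measures and potentials}
We refer to \cite{ag} for classical potential theory. A measure is \emph{diffuse} if it vanishes on sets of zero $2$-capacity, that is, on polar sets. The Riesz measure of a locally bounded subharmonic function is diffuse. We denote by $G$ the Green operator of $-\Delta$ in $\Omega$. A \emph{potential} is a function $G\sigma\not\equiv\infty$ with $\sigma\ge0$. A subharmonic function lying below a potential is nonpositive.

If $\Delta w$ is a Radon measure, we use the quasicontinuous representative of $w$. If this measure is diffuse, Kato's inequality holds in the form
\begin{equation}\label{kato}
\Delta w^+\ge\chi_{\{w\ge0\}}\Delta w
\end{equation}
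(see \cite{bp}). The following comparison principle is an immediate consequence.

\begin{lemma}\label{cp}
Let $\Delta w$ be a diffuse Radon measure in $\Omega$ which is nonnegative on $\{w\ge0\}$. If $w$ lies below a potential, then $w\le0$.
\end{lemma}

\subsection{Nonnegative subharmonic functions}
If $U\ge0$ is subharmonic, testing with a cut-off function gives
\begin{equation}\label{mass}
\nu_U(B_r(x))\le Cr^{-2}\int_{B_{2r}(x)}U .
\end{equation}

Let $U_*(x)=\frac{\Gamma(|x|)-\Gamma(5/4)}{\Gamma(3/2)-\Gamma(5/4)}$, and let $\cU$ be the class of nonnegative subharmonic functions on $\rn$ which equal $U_*$ outside $B_2$. They all have the same finite mass $\nu_U(\rn)$. If $0\le U\le1$ is subharmonic in $B_2$, then $\max(U,U_*)$, continued by $U_*$, belongs to $\cU$ and agrees with $U$ in $B_{5/4}$. We call it the \emph{extension} of $U$.

For $U\in\cU$ we use the averages
$$
A(x,r)=c_N\int_{\rn}\frac{r^3\,U(z)\,dz}{(r^2+|x-z|^2)^{\frac{N+3}2}},\qquad \phi_k(x)=-\log_2A(x,r_k),
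$$
where $c_N$ makes the kernel a probability density. The kernel $P_r(z)$ satisfies $r\partial_rP_r=-\operatorname{div}(zP_r)=\frac{c_N}{N+1}\Delta\big(r^3(r^2+|z|^2)^{-\frac{N+1}2}\big)$. Hence
\begin{equation}\label{der}
r\,\partial_rA(x,r)=\frac{c_N}{N+1}\int_{\rn}\frac{r^3\,d\nu_U(z)}{(r^2+|x-z|^2)^{\frac{N+1}2}} .
\end{equation}
Thus $A(x,r)$ decreases to $U(x)$ as $r\to0$, and
\begin{equation}\label{L1}
\int_{\rn}\big(A(x,r)-U(x)\big)\,dx=Cr^2 .
\end{equation}
From the form of the kernel and the mean value inequality we also get
\begin{equation}\label{Aprop}
A(x,2r)\le8A(x,r),\qquad \sup_{B_r(x)}A(\cdot,r)+\sup_{B_{6r}(x)}U\le CA(x,r),\qquad \inf_{B_1}A(\cdot,1)\ge c_*,
\end{equation}
where $C$ and $c_*>0$ depend only on $N$. In particular $0\le\phi_{k+1}-\phi_k\le3$. This upper bound is the reason for using a kernel with a polynomial tail.

We say that $k$ is \emph{active} at $x$ if $\phi_{k+1}(x)-\phi_k(x)\ge\frac12$. For a nonempty set $E$ we put
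$$
\beta_E(r)=\int_{\rn}\frac{r}{r+\dist(z,E)}\,d\nu_U(z).
$$
This quantity is at most $\nu_U(\rn)$, and it decreases to $\nu_U(\overline E)$ as $r\to0$.

\begin{lemma}\label{net}
Let $Y\subset E$ be $\frac{r_k}4$-separated, and let $k$ be active at every point of $Y$. Then $\sum_{y\in Y}r_k^{N-2}A(y,r_k)\le C\beta_E(r_k)$, with $C=C(N)$.
\end{lemma}

\begin{proof}
Let $r=r_k$. By \eqref{der}, for $y\in Y$,
$$
A(y,r)\le C\big(A(y,r)-A(y,\tfrac r2)\big)\le C\int_{\rn}\frac{r^3\,d\nu_U(z)}{(r+|y-z|)^{N+1}} .
$$
It remains to observe that $\sum_{y\in Y}r^N(r+|y-z|)^{-N-1}\le C(r+\dist(z,E))^{-1}$.
\end{proof}

\subsection{The dimension of harmonic measure}
The dimension of a measure is the infimum of the Hausdorff dimensions of the Borel sets that carry it. Let $d_N$ be the supremum of the dimensions of the harmonic measures of bounded domains in $\rn$. Then $d_2=1$ \cite{jw} and $d_N<N$ \cite{bou}, while $d_N>N-1$ for $N\ge3$ \cite{wo,lvv}. We set
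$$
a_N=d_N-N+2\in[1,2),\qquad\text{so that}\qquad \gamma_N=\frac2{a_N}-1 .
$$
The value of $d_N$ is unknown for $N\ge3$. Badger and Jain \cite{bj} have recently shown that $d_N<N-1+e^{-2}$ and $d_3<2.083$. This gives $\gamma_N>0.76$ in every dimension, and $\gamma_3>0.84$.

We call $a>0$ \emph{admissible} if there are a nonnegative subharmonic function $U$ on an open set, and a compact subset $E$, such that
\begin{equation}\label{adm}
\nu_U(E)>0,\qquad \sup_{B_r(x)}U\le Cr^a\quad\text{for all $x\in E$ and all small $r$.}
\end{equation}
After localizing, rescaling and extending, we may always assume that $U\in\cU$ and $E\subset B_1$. The next lemma only uses classical tools. A more refined description of $d_N$ in terms of subharmonic functions is given in \cite{bj}.

\begin{lemma}\label{aN}
Every $a\in(0,a_N)$ is admissible, and no $a>a_N$ is.
\end{lemma}

\begin{proof}
Let $D$ be a bounded domain, and let $\mathcal G$ and $\omega$ be its Green function and harmonic measure with a given pole. Away from the pole, $\mathcal G$ extends to a subharmonic function with Riesz measure $\omega$, which vanishes outside $D$ except on a polar set. Put $s=N-2+a$.

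If $a<a_N$, choose $D$ such that $\omega$ has dimension larger than $s$. The set where $\limsup_{r\to0}r^{-s}\omega(B_r(x))=\infty$ is $\mathcal H^s$-null, so it does not carry $\omega$. Hence there is a compact set $E\subset\partial D$, with $\omega(E)>0$, on which $\mathcal G=0$ and $\omega(B_r(x))\le Cr^s$. For $x\in E$ and small $r$, the mean of $\mathcal G$ over $\partial B_r(x)$ equals $\int_0^r\omega(B_t(x))\Gamma'(t)\,dt\le Cr^a$. This gives \eqref{adm}.

Conversely, let \eqref{adm} hold with $U\in\cU$ and $E\subset B_1$. Let $D$ be the component of $B_4\setminus E$ containing $B_4\setminus B_1$, with pole on $\partial B_3$. Since $U$ tends to $0$ at $E$, the maximum principle in $B_2\setminus E$ gives $w:=U-C\mathcal G\le0$ in $B_2$ for large $C$. Moreover $w=0$ on $E$ up to a polar set, so \eqref{kato} yields $\nu_U\le C\omega$ on $E$. If $Z$ carries $\omega$, it follows that $\nu_U(E\cap Z)>0$. By \eqref{mass}, $\nu_U(B_r(x))\le Cr^s$ for $x\in E$. Therefore $Z$ has dimension at least $s$, and $a\le a_N$.
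\end{proof}

\section{Notion of solution and main results}\label{s3}

From now on $\mu$ is a nonnegative bounded diffuse measure on $\Omega$, and
$$
0\le g\in L^m(\Omega),\qquad \frac N2<m\le\infty .
$$

\begin{definition}\label{def}
A nonnegative $u\in L^1_{\rm loc}(\Omega)$ is a \emph{solution} of \eqref{P} if $\Delta u$ is a Radon measure, $u>0$ $\mu$-a.e., $G[h(u)(\mu+g)]\not\equiv\infty$, and
$$
u=G[h(u)(\mu-g)] .
$$
\end{definition}

\begin{remark}
A solution satisfies $-\Delta u=h(u)(\mu-g)$ in $\mathcal D'(\Omega)$. The Green representation is a way of imposing the boundary condition which requires no regularity of $\Omega$. We do not assume \eqref{lower}, since its validity is what we want to decide. The convention $h(0)=0$ is the usual one for \eqref{AP}.
\end{remark}

Our result on problem \eqref{P} is the following.

\begin{theorem}\label{main}
Let $S\subset\Omega$ be a compact set with $\mu(\Omega\setminus S)>0$, and consider functions $g$ vanishing outside $S$.
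\begin{enumerate}
\item[(i)] If $\gamma<(1-\frac1m)\gamma_N$, there is $\delta>0$ such that \eqref{P} has exactly one solution whenever $\|g\|_{L^m}\le\delta$. This solution satisfies \eqref{lower}.
\item[(ii)] If $\gamma\ge(1-\frac1m)\gamma_N$ and $S$ contains a ball of zero $\mu$-measure, there are functions $g$ of arbitrarily small $L^m$ norm for which \eqref{P} has more than one solution, and one of them violates \eqref{lower}.
\item[(iii)] Let $\gamma\ge\gamma_N$, and let $g\not\equiv0$ be any continuous function as above with $\mu(\supp g)=0$. Then, for all small $\lambda>0$, problem \eqref{P} with datum $\mu-\lambda g$ has infinitely many solutions.
\end{enumerate}
\end{theorem}

It follows from two local theorems, in which no smallness is required. The first one says that, below the threshold, supersolutions are superharmonic up to a scale invariant error.

\begin{theorem}\label{reg}
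Let $\gamma<(1-\frac1m)\gamma_N$ and $\alpha=\frac{2-N/m}{1+\gamma}$. Let $0\le u\in L^1_{\rm loc}(\Omega)$ satisfy $gh(u)\in L^1_{\rm loc}(\Omega)$ and $\Delta u\le gh(u)$ in $\mathcal D'(\Omega)$. Then
\begin{equation}\label{mean}
\fint_{B_r(x)}u\le u(x)+C\|g\|_{L^m}^{\frac1{1+\gamma}}\,r^\alpha
\end{equation}
for every Lebesgue point $x$ of $u$ and every $B_r(x)\subset\subset\Omega$, with $C=C(N,\gamma,m)$.

If moreover $|\Delta u|\le gh(u)$, then
\begin{equation}\label{harnack}
\sup_{B_r(x)}u\le C\Big(\inf_{B_r(x)}u+\|g\|_{L^m}^{\frac1{1+\gamma}}\,r^\alpha\Big)\qquad\text{whenever }B_{4r}(x)\subset\subset\Omega,
\end{equation}
and $u$ is locally of class $C^{0,\alpha}$ if $\alpha<1$, of Zygmund class if $\alpha=1$, and of class $C^{1,\alpha-1}$ if $\alpha>1$.
\end{theorem}

The second one says that, from the threshold on, every strict subsolution can be approximated by irregular solutions with the same boundary values.

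\begin{theorem}\label{wild}
Let $\gamma\ge\gamma_N$, let $D\subset\rn$ be bounded and open, and let $g\in C(D)$ be positive. Let $v\in C^1(D)$ be positive, with $\Delta v\in L^1(D)$ and $\Delta v>gv^{-\gamma}$ a.e. Then for every $\eta>0$ there is a function $u$ with the following properties.
\begin{enumerate}
\item[(a)] $0\le u\le(1+\eta)v$, and $u\ge(1-\eta)v$ outside a set of measure at most $\eta$. If $\gamma\ge1$, then $u>0$ a.e.
\item[(b)] $gh(u)\in L^1(D)$ and $\Delta u=gh(u)$ in $\mathcal D'(D)$.
\item[(c)] $\essinf_Bu=0$ for every ball $B\subset D$.
\item[(d)] The function $w=u-v$, extended by zero, satisfies $\Delta w=(\Delta u-\Delta v)\chi_D$ in $\mathcal D'(\rn)$. If $v$ is bounded, then $w\in H^1_0(D)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $g=1$. For $\gamma<\gamma_N$ every distributional solution of \eqref{AP} is of class $C^{1,\frac{1-\gamma}{1+\gamma}}$, and the solution $c(x_1^+)^{2/(1+\gamma)}$ shows that the exponent is optimal. For $\gamma\ge\gamma_N$, Theorem \ref{wild} applies in $D=B_1$ with $v=1+|x|^2$. It gives bounded solutions in $H^1(B_1)$, equal to $2$ on $\partial B_1$, which are discontinuous at every point where they are positive.
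\end{remark}

\begin{remark}
When $\gamma<1$ the irregular solutions may vanish on a set of positive Lebesgue measure. However, those in Theorem \ref{main}(ii) are positive $(\mu+g)$-a.e., so the threshold is not an effect of the convention $h(0)=0$. They satisfy (c) in a ball $D$ without vanishing identically there. This shows that \eqref{mean} fails, with any constant, whenever $\gamma\ge(1-\frac1m)\gamma_N$.
\end{remark}

\subsection{The basic estimate}
By Lemma \ref{aN}, a nonnegative subharmonic function cannot decay like $r^b$, $b>a_N$, on a set of positive Riesz measure. The key to Theorem \ref{reg} is that this qualitative fact implies a uniform estimate at each single scale.

\begin{proposition}\label{decay}
Let $b>a_N$. There are $C,\tau>0$, depending only on $N$ and $b$, such that
$$
\nu_U\big(\{x:\ A(x,r)\le r^bA(x,1)\}\big)\le Cr^\tau\qquad\text{for all }U\in\cU,\ 0<r\le1 .
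$$
\end{proposition}

\begin{proof}
Fix $a\in(a_N,b)$.

\emph{Step 1: compactness.} For $0<\rho<1$ and a subharmonic function $0\le W\le1$ in $B_3$, consider the compact set
$$
E_\rho(W)=\Big\{z\in\overline{B_1}:\ \sup_{B_s(z)}W\le s^a\ \text{ for }\rho\le s\le1\Big\}.
$$
We claim that $\eta(\rho):=\sup_W\nu_W(E_\rho(W))$ tends to $0$ with $\rho$. Otherwise there are $\rho_j\to0$ and $W_j$ with $\nu_{W_j}(E_{\rho_j}(W_j))\ge c>0$. Along a subsequence, $W_j$ converges in $L^1_{\rm loc}$ to a subharmonic function $W$, the Riesz measures converge weakly, and $E_{\rho_j}(W_j)$ converges to a compact set $E$ in the Hausdorff distance. Then $\nu_W(E)\ge c$, and $W\le s^a$ in $B_s(z)$ for $z\in E$ and $s\le1$. So $a$ is admissible, contrary to Lemma \ref{aN}.

\emph{Step 2: a gain over finitely many scales.} We claim that for every $\eps\in(0,1)$ there is an integer $L=L(N,a,\eps)$ with the following property. If
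\begin{equation}\label{hyp}
\phi_j(x)-\phi_k(x)\ge a(j-k)
\end{equation}
for all $x$ in a nonempty set $E$ and for $k\le j\le k+L$, then
\begin{equation}\label{gain}
\beta_E(r_{k+L})\le\eps\,\beta_E(r_k).
\end{equation}

Let $L=2\ell$ and $r=r_k$, and let $Y$ be a maximal $\frac r4$-separated subset of $E$. Suppose that $|z-x|<r_{k+\ell}$ for some $x\in E$, and pick $y\in Y$ with $|x-y|<\frac r4$. Then $z\in B_r(y)$. By \eqref{Aprop} and \eqref{hyp}, for $r_{k+\ell}\le s\le r$,
$$
\sup_{B_s(z)}U\le CA(x,s)\le C(s/r)^aA(x,r)\le C_1(s/r)^aA(y,r).
$$
We may take $C_1$ so large that $W_y=U(y+r\,\cdot)/(C_1A(y,r))$ is at most $1$ in $B_3$. Then $(z-y)/r\in E_{2^{-\ell}}(W_y)$. Since $a>1$, $k$ is active on $E$, and Lemma \ref{net} gives
$$
\nu_U\big(\{\dist(\cdot,E)<r_{k+\ell}\}\big)\le C_1\eta(2^{-\ell})\sum_{y\in Y}r^{N-2}A(y,r)\le C\eta(2^{-\ell})\beta_E(r).
$$
Where $\dist(\cdot,E)\ge r_{k+\ell}$, the integrand of $\beta_E(r_{k+L})$ is at most $2^{1-\ell}$ times that of $\beta_E(r)$. Thus $\beta_E(r_{k+L})\le(C\eta(2^{-\ell})+2^{1-\ell})\beta_E(r)$, and \eqref{gain} holds for large $\ell$.

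\emph{Step 3: counting scales.} Let $\kappa=\frac{b-a}4$, define $\eps$ by $\eps^\kappa=\frac14$, and take $L$ from Step 2. Let $r_{n+1}<r\le r_n$. We may assume that $n$ is large. If $A(x,r)\le r^bA(x,1)$, then $\phi_n(x)-\phi_0(x)\ge bn-3$.

Call $k<n$ \emph{good} for $x$ if \eqref{hyp} holds for $k\le j\le n$. We count the good indices by the argument of Pliss \cite{pl}. Let $\psi_k=\phi_k(x)-ak$ and $\Psi_k=\min_{k\le j\le n}\psi_j$. The difference $\Psi_{k+1}-\Psi_k$ vanishes if $k$ is not good, and is at most $\psi_{k+1}-\psi_k\le3$ if $k$ is good. Also $\Psi_n-\Psi_0\ge\psi_n-\psi_0\ge(b-a)n-3$. So, for large $n$, at least $\kappa n$ indices in $\{0,\dots,n-L\}$ are good for $x$. At least $\kappa n/L$ of them are congruent modulo $L$.

Consider the sets $I\subset\{0,\dots,n-L\}$ which lie in one residue class modulo $L$ and have at least $\kappa n/L$ elements. There are at most $L2^{n/L}$ of them. Let $E_I$ be the closed set of points for which all $k\in I$ are good. If $E_I\neq\emptyset$, we apply \eqref{gain} once for each $k\in I$ and use the monotonicity of $\beta_{E_I}$ to obtain
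$$
\nu_U(E_I)\le\beta_{E_I}(r_n)\le\eps^{\kappa n/L}\nu_U(\rn)=C4^{-n/L}.
$$
The sets $E_I$ cover the set in the statement, whose measure is therefore at most $CL2^{-n/L}\le Cr^{1/L}$.
\end{proof}

\section{Proof of Theorem \ref{reg}}\label{s4}

In this section $\gamma m'<\gamma_N$ and $\alpha=\frac{2-N/m}{1+\gamma}$. Constants depend only on $N$, $\gamma$ and $m$. We first deal with subharmonic functions $U$ such that
\begin{equation}\label{H}
U\ge0,\qquad 0\le\Delta U\in L^1_{\rm loc},\qquad \|U^\gamma\Delta U\|_{L^m}\le1 .
\end{equation}
These conditions are invariant under $U\mapsto r^{-\alpha}U(x+r\,\cdot)$. The first lemma improves the linear bound \eqref{mass} to a sublinear one.

\begin{lemma}\label{sublinear}
There is $\sigma\in(0,1)$ such that, if \eqref{H} holds and $U\le M$ in $B_{2r}(x)$, then
$$
\nu_U(B_r(x))\le CM^{1-\sigma}r^{N-2+\alpha\sigma}.
$$
\end{lemma}

\begin{proof}
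By scaling we take $B_r(x)=B_1$, and by \eqref{mass} we may assume $M\ge1$. Let $W\in\cU$ be the extension of $U/M$, and let $A$ denote its averages. Then $\|W^\gamma\Delta W\|_{L^m(B_1)}\le M^{-1-\gamma}\le1$. Since $\gamma m'<\frac2{a_N}-1$, we can choose $b>a_N$ with
$$
\gamma m'<\frac2b-1 .
$$
For $0<t\le c_*/2$ define $s\le1$ by $c_*s^b=2t$. If $x\in B_1$ and $W(x)\le t$, then either $A(x,s)\le2t\le s^bA(x,1)$, or $x$ belongs to $X_t=B_1\cap\{A(\cdot,s)-W>t\}$. By \eqref{L1},
$$
|X_t|\le Cs^2/t=Ct^{\frac2b-1}.
$$
Proposition \ref{decay} and H\"older's inequality now give, for some $\sigma\in(0,1)$,
$$
\nu_W\big(B_1\cap\{t/2<W\le t\}\big)\le Ct^{\tau/b}+Ct^{-\gamma}|X_t|^{1/m'}\le Ct^\sigma .
$$
In the same way $\nu_W(B_1\cap\{W=0\})\le Ct^{\tau/b}+\nu_W(X_t)$, and this tends to $0$ with $t$ because $\Delta W\in L^1(B_1)$. Summing over dyadic levels, we get $\nu_W(B_1\cap\{W\le t\})\le Ct^\sigma$ for small $t$, and hence for all $t\le1$. Therefore
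$$
\nu_W(B_1)\le Ct^\sigma+CM^{-1-\gamma}t^{-\gamma},
$$
and the choice $t=1/M$ gives the result.
\end{proof}

\begin{lemma}\label{morrey}
If \eqref{H} holds in $B_{6r}(x)$, then $\nu_U(B_r(x))\le Cr^{N-2+\alpha}$.
\end{lemma}

\begin{proof}
We take $B_{6r}(x)=B_3$ and put $M(R)=\sup_{B_R}U$, which is finite for $R\le2$. Let $1\le R<R'\le2$, $\delta=R'-R$ and $B=B_{R+\delta/2}$. Lemma \ref{sublinear} applies, with $M=M(R')$, to balls centred in $B$ of radius at most $\delta/4$. By a covering argument,
$$
\nu_U(B\cap B_s(y))\le C\delta^{-N}M(R')^{1-\sigma}s^{N-2+\alpha\sigma}\qquad\text{for }y\in B,\ s\le4 .
$$
Hence the Green potential $w$ of $\nu_U$ in $B$ satisfies $0\le w\le C\delta^{-N}M(R')^{1-\sigma}$. The function $U+w$ is nonnegative and harmonic in $B$. The inequalities of Harnack and Young give
$$
M(R)\le C\delta^{-N}\inf_{B_1}U+C\delta^{-2N}M(R')^{1-\sigma}\le\frac12M(R')+C\delta^{-2N/\sigma}\Big(\inf_{B_1}U+1\Big).
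$$
By the standard iteration lemma \cite[Lemma 6.1]{giu}, $M(1)\le C(\inf_{B_1}U+1)$. If $\inf_{B_1}U\le1$, then $\nu_U(B_{1/2})\le C$ by \eqref{mass}. Otherwise the same bound follows directly from \eqref{H}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Multiplying $u$ by a constant, we may assume $\|g\|_{L^m}=1$.

\emph{Proof of \eqref{mean}.} Since $\Delta u$ is a Radon measure, $u\in W^{1,1}_{\rm loc}(\Omega)$ has traces on spheres, and it is enough to prove \eqref{mean} for spherical means. By scaling we take $B_r(x)=B_1$.

We construct a subharmonic minorant of $u$ with the same trace. Let $F=gh(u)$, and let $u_n$ and $F_n$ be mollifications of $u$ and $F$, so that $\Delta u_n\le F_n$. Let $U_n$ solve the monotone problem
$$
\Delta U_n=F_n\,T_1(nU_n^+)\ \text{ in }B_1,\qquad U_n=u_n\ \text{ on }\partial B_1 .
$$
By comparison, $0\le U_n\le u_n+\frac1n$. As $0\le\Delta U_n\le F_n$, a subsequence of $\Delta U_n$ converges weakly in $L^1(B_1)$ to a function $F'$ with $0\le F'\le F$. Then $U_n$ converges in distributions to $U=H-w$, where $H$ is the Poisson integral of $u$ and $w$ is the Green potential of $F'$ in $B_1$. We have $0\le U\le u$ a.e. Thus $U^\gamma\Delta U\le u^\gamma F\le g$, and \eqref{H} holds in $B_1$.

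We claim that $w(0)\le C$. The contribution of $B_{1/2}$ is bounded by Lemma \ref{morrey}. The shell $\{2^{-j-1}<1-|y|\le2^{-j}\}$, $j\ge1$, is covered by $C2^{j(N-1)}$ balls of radius $2^{-j-4}$ to which that lemma applies. So its mass is at most $C2^{j(1-\alpha)}$, while the Green function is at most $C2^{-j}$ on it. Summing over $j$ proves the claim. Since $0$ is a Lebesgue point of $u$, we have $U(0)\le u(0)$, and
$$
\fint_{\partial B_1}u=H(0)=U(0)+w(0)\le u(0)+C .
$$

\emph{Proof of the remaining assertions.} Let $B_{4r}(x)\subset\subset\Omega$. Using \eqref{mean} on balls of radius $3r$ centred in $B_r(x)$, and restoring the norm of $g$, we obtain the weak Harnack inequality
\begin{equation}\label{weak}
\fint_{B_{2r}(x)}u\le C\Big(\essinf_{B_r(x)}u+\|g\|_{L^m}^{\frac1{1+\gamma}}\,r^\alpha\Big).
\end{equation}
Let again $\|g\|_{L^m}=1$, and assume $|\Delta u|\le gh(u)$. Then $\Delta(u-r^\alpha)^+\ge-r^{-\alpha\gamma}g$ by \eqref{kato}. Since $m>N/2$ and $2-\frac Nm-\alpha\gamma=\alpha$, the local maximum principle gives $\sup_{B_r(x)}u\le C\fint_{B_{2r}(x)}u+Cr^\alpha$. This proves \eqref{harnack}.

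Finally, in $B_r(x)$ the function $u$ is uniformly within $Cr^\alpha$ of a harmonic function. Indeed, if $\inf_{B_r(x)}u\le r^\alpha$, by \eqref{harnack} we can take the zero function. Otherwise $|\Delta u|\le r^{-\alpha\gamma}g$ in $B_r(x)$, and we take the harmonic replacement of $u$. As $\alpha<2$, Campanato's iteration shows that, locally uniformly, $u$ is within $O(r^\alpha)$ of an affine function on each ball of radius $r$. This is the stated regularity.
\end{proof}

\section{The case $\gamma\ge\gamma_N$}\label{s5}

In this section we prove Theorem \ref{wild}. We now set $\alpha=\frac2{1+\gamma}$, so that $\alpha\le a_N$.

\subsection{The building block}
We need subsolutions of $\Delta V=\eps h(V)$ of unit size for which the right hand side accounts for a fixed amount of mass, however small $\eps$ is. For $\gamma\ge1$ a one-dimensional profile will do. For $\gamma<1$ we start from harmonic measure. In order to include the endpoint $\gamma=\gamma_N$, we ask for the decay $r^\alpha$ at many scales rather than at all scales.

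\begin{lemma}\label{scales}
Let $\gamma_N\le\gamma<1$. There is $c=c(N)>0$ with the following property. For every $n\in\mathbb N$ there are a smooth subharmonic function $0<U\le1$ on $\overline{B_4}$ and an open set $E\subset B_{1/3}$, with $\int_E\Delta U\ge c$, such that each $x\in E$ satisfies
\begin{equation}\label{small}
\sup_{B_{2r_j}(x)}U\le r_j^\alpha
\end{equation}
for at least $n$ integers $j\ge4$.
\end{lemma}

\begin{proof}
We have $1<\alpha\le a_N$. By Lemma \ref{aN} there is an admissible $a\in[1,\alpha)$ with $(n+3)(\alpha-a)\le\frac1{10}$. Let $U_0\in\cU$ and $E_0\subset B_1$ be as in \eqref{adm}, and let $\nu$, $A$, $\phi_k$, $\beta$ refer to $U_0$.

Fix $x\in E_0$. Since $U_0(z)\le C|z-x|^a$ and $a<3$, we have $\phi_k(x)\ge ak-O(1)$. The increments of $\phi_k$ are at most $3$, and are less than $\frac12$ at inactive indices. As $a\ge1$, the active indices have lower density at least $\frac15$.

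Put $\psi_k=\phi_k(x)-\alpha k$. Call $k$ \emph{recurrent} if $\psi_j\ge\psi_k-1$ for at least $n+3$ indices $j>k$. If $\sup_k\psi_k=\infty$, every index is recurrent. Otherwise the integer parts of $\psi_0,\dots,\psi_K$ take at most $(\alpha-a)K+O(1)$ values. Among the indices $k\le K$ with a given integer part, only the last $n+3$ can fail to be recurrent. In both cases the indices which are active and recurrent have lower density at least $\frac1{10}$.

Let $E_k$ be the set of points of $E_0$ at which $k\ge1$ is active and recurrent. By Fatou's lemma, $\nu(E_k)\ge\frac1{11}\nu(E_0)$ for infinitely many $k$. Fix one of them so large that $\beta_{E_0}(r_k)\le2\nu(E_0)$, and let $Y$ be a maximal $\frac{r_k}4$-separated subset of $E_k$. By Lemma \ref{net},
$$
\sum_{y\in Y}r_k^{N-2}A(y,r_k)\le C\nu(E_k)\le C\sum_{y\in Y}\nu\big(E_k\cap B_{r_k/4}(y)\big),
$$
where $C$ depends only on $N$. Choose $y\in Y$ with $r_k^{N-2}A(y,r_k)\le C\nu(E_k\cap B_{r_k/4}(y))$, and set $W=U_0(y+r_k\,\cdot)/(C_1A(y,r_k))$.

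The inequality $\psi_{k+j}\ge\psi_k-1$ means that $A(x,r_kr_j)\le2r_j^\alpha A(x,r_k)$. So, if $C_1=C_1(N)$ is large, \eqref{Aprop} shows that $W\le\frac12$ in $B_5$, and that there is a set $E'\subset B_{1/4}$ with $\nu_W(E')\ge2c(N)$, at each point $x$ of which $\sup_{B_{4r_j}(x)}W\le\frac12r_j^\alpha$ for at least $n$ integers $j\ge4$. For large $J$, these integers can be taken not larger than $J$ on a subset $E''$ with $\nu_W(E'')\ge c(N)$. Let $U$ be the mollification of $W$ at scale $r_J$, plus $\frac12r_J^\alpha$, and let $E$ be the $r_J$-neighbourhood of $E''$. They have the required properties.
\end{proof}

\begin{lemma}\label{block}
Let $\gamma\ge\gamma_N$. There is $c_0=c_0(N,\gamma)>0$ such that, for every small $\eps>0$, there is $V\in C^1(\overline{B_3})$ with $\Delta V\in L^1(B_3)$ and
\begin{gather*}
0\le V\le8,\qquad V\ge\tfrac14\ \text{ outside }B_1,\qquad \eps\int_{B_{1/2}}h(V)\ge c_0,\\
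\Delta V\ge\eps h(V)\ \text{ a.e.},\qquad \Delta V=0\ \text{ a.e. on }\{V=0\}.
\end{gather*}
If $\gamma\ge1$, then $V>0$.
\end{lemma}

\begin{proof}
\emph{The case $\gamma\ge1$.} Let $y$ be the even solution of $y''=\eps y^{-\gamma}$ with $y(0)=y_0>0$. If $y_0=\frac14$ and $\eps$ is small, then $y(3)<1$. Since $(y')^2=2\eps\int_{y_0}^ys^{-\gamma}ds$ and $\gamma\ge1$, we have $y(3)>1$ for small $y_0$. Choose $y_0<\frac14$ with $y(3)=1$. By convexity $y'(3)\ge\frac14$. As $y'$ is concave on $[0,3]$, it follows that $\int_0^{1/4}\eps y^{-\gamma}=y'(\frac14)\ge\frac1{48}$. We take $V(x)=y(x_1)+((|x|-\frac12)^+)^2$.

\emph{The case $\gamma<1$.} Take $U$ and $E$ from Lemma \ref{scales} with $n\ge1/\eps$, and put $q=\Delta U/U\ge0$. Let $W$ minimize
$$
\frac12\int_{B_4}\big(|\nabla W|^2+qW^2\big)+\frac\eps{1-\gamma}\int_{B_{1/2}}(W^+)^{1-\gamma}
$$
in $U+H^1_0(B_4)$. By truncation, $0\le W\le1$. We first check that
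\begin{equation}\label{EL}
\Delta W=qW+F\ \text{ in }\mathcal D'(B_4),\qquad F:=\eps h(W)\chi_{B_{1/2}}\in L^1(B_4).
\end{equation}
This is classical \cite{ph,gg}, and the constants in this verification may depend on $\eps$ and $q$. If $H$ is the harmonic replacement of $W$ in a ball $B$ of radius $r$, minimality gives $\int_B|\nabla(W-H)|^2\le C\int_B|W-H|^{1-\gamma}$. By Poincar\'e's inequality, $\fint_B|\nabla(W-H)|^2\le Cr^{2(\alpha-1)}$. Hence $W\in C^{1,\alpha-1}_{\rm loc}(B_4)$ and, as $W\ge0$, we have $|\nabla W|^2\le CW^{1-\gamma}$ locally. Outside $\overline{B_{1/2}}$ the function $W$ solves $\Delta W=qW$. By the strong maximum principle and Hopf's lemma, $\{W=0\}$ is a compact subset of $B_{1/2}$. The equation holds in $\{W>0\}$. Testing it with $\varphi\,\theta_t$, where $0\le\varphi\in\mathcal D(B_4)$ and $\theta_t=\frac1tT_t((W-t)^+)$, we get
$$
\int\varphi\,\theta_t\,(qW+F)+\int\theta_t\,\nabla W\cdot\nabla\varphi=-\frac1t\int_{\{t<W<2t\}}\varphi|\nabla W|^2 .
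$$
The right hand side is nonpositive, so $F\in L^1$. Its modulus is at most $C\int_{\{t<W<2t\}}W^{-\gamma}$, which then tends to $0$ with $t$. This proves \eqref{EL}.

Now we bound $\int F$ from below, with constants independent of $\eps$. The function $w=U-W\in H^1_0(B_4)$ solves $-\Delta w+qw=F$. Hence $W\le U$. Testing with $\frac1tT_t(w)$ and letting $t\to0$ gives $\int qw\le\int F$. Therefore
\begin{equation}\label{split}
c\le\int_EqU\le\int_E\Delta W+\int_{B_4}F .
\end{equation}
For $j\ge4$, let $Z_j$ be the set of $x\in E$ satisfying \eqref{small}. We cover $Z_j$ by balls of radius $r_j$ centred at $r_j$-separated points of $Z_j$. The doubled balls have bounded overlap and lie in $B_{1/2}\cap\{W\le r_j^\alpha\}$. By \eqref{mass}, and since $1-\frac2\alpha=-\gamma$,
$$
n\int_E\Delta W\le\sum_{j\ge4}\int_{Z_j}\Delta W\le C\int_{B_{1/2}\cap\{W>0\}}W\sum_{j:\ r_j^\alpha\ge W}r_j^{-2}\le C\int_{B_{1/2}}h(W)=\frac C\eps\int_{B_4}F .
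$$
As $n\eps\ge1$, \eqref{split} yields $\int F\ge c_0$.

Finally we take $V=W+\zeta$, with $\zeta=((|x|-\frac12)^+)^\alpha$. Outside $\overline{B_{1/2}}$ we have $\Delta V\ge\Delta\zeta\ge\alpha(\alpha-1)\zeta^{-\gamma}\ge\eps V^{-\gamma}$ for small $\eps$. The other properties are clear.
\end{proof}

\subsection{Reducing the defect of a subsolution}
Let $D$ and $g$ be as in Theorem \ref{wild}. We denote by $\cS$ the class of nonnegative functions $u\in C^1(D)$, $u\not\equiv0$, with $\Delta u\in L^1(D)$, whose \emph{defect}
$$
R_u=\Delta u-gh(u)
$$
is positive a.e. on $\{u>0\}$ and zero a.e. on $\{u=0\}$. We will concentrate part of the defect into point masses. This digs narrow wells in the graph of $u$, at the critical scale of Cioranescu and Murat \cite{cm}. At the bottom of each well we place a copy of the block.

\begin{lemma}\label{step}
There is $\theta=\theta(N,\gamma)\in(0,1)$ such that, given $u\in\cS$, $\eta>0$ and a ball $B^*\subset D$, there is $\tilde u\in\cS$ with the following properties.
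\begin{enumerate}
\item[(1)] $\tilde u-u$ has compact support in $\{u>0\}$, $\tilde u\le(1+\eta)u$, and $\tilde u\ge(1-\eta)u$ outside a set of measure at most $\eta$. If $\gamma\ge1$ and $u>0$, then $\tilde u>0$.
\item[(2)] $\int_DR_{\tilde u}\le(1-\theta)\int_DR_u$ and $\int_D|\Delta(\tilde u-u)|\le3\int_DR_u$.
\item[(3)] $\inf_{B^*}\tilde u<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal R=\int_DR_u>0$. We may assume $u\not\equiv0$ in $B^*$, since otherwise (3) follows from (1).

\emph{Step 1: smoothing part of the defect.} Choose a bounded function $f$ with compact support in $\{u>0\}$, such that $0\le f\le\frac12R_u$, $\int f\ge\frac13\mathcal R$ and $\int_{B^*}f>0$. Let $f_*$ be a mollification of $f$, and put $u_0=u+\Gamma*(f_*-f)$. By the mean value properties of $\Gamma$, the $C^1$ function $u_0-u$ is nonnegative and is supported near $\supp f$. It tends to zero uniformly with the mollification parameter. We fix this parameter so small that $u_0\in\cS$, $\int_{B^*}f_*>0$, and
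\begin{equation}\label{u0}
u\le u_0\le(1+\eta)u,\qquad R_{u_0}\ge f_*,\qquad \int_Dg\,|h(u_0)-h(u)|\le\theta\mathcal R,
\end{equation}
where $\theta$ will be chosen in Step 4.

Since $f_*$ is continuous, there is $\lambda_0>0$ such that, for all small $\rho$, we can find finitely many disjoint balls $B_\rho(x_i)$ and numbers $\lambda_i\ge\lambda_0$ with
\begin{equation}\label{pack}
f_*\ge2\lambda_i\ \text{ in }B_\rho(x_i),\qquad \sum_i\lambda_i|B_\rho|\ge c(N)\mathcal R,
\end{equation}
and with one of the balls contained in $B^*$. All these balls lie in the compact set $\supp f_*$, where $u_0$ and $g$ are positive. Below, limits are taken as $\rho\to0$ and are uniform in $i$. The symbol $\approx$ denotes comparability with constants independent of $\rho$ and $i$.

\emph{Step 2: the well.} Consider one of the balls. We take $x_i=0$ and drop the index. Let $Q=\frac12\lambda|B_\rho|\approx\rho^N$, and set
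$$
s=\rho^{\frac N{N-1}}\ \text{ if }N\ge3,\qquad s=\rho^{2+\gamma}\ \text{ if }N=2 .
$$
Let $p$ be the radial function which vanishes outside $B_\rho$ and solves
$$
\Delta p=Q\delta_0+\frac Q{|B_s|}\chi_{B_s}-\lambda\chi_{B_\rho}\quad\text{in }\rn .
$$
For $r\le\rho$ we have $p'(r)=Q\,\Gamma'(r)\big(1+\min(1,(r/s)^N)-2(r/\rho)^N\big)\ge0$. So $p$ increases from $-\infty$ to $0$, and $|p(s)|\le2Q(\Gamma(\rho)-\Gamma(s))\to0$. Define $t<s$ and $\ell$ by
$$
p(t)=-u_0(0),\qquad 10\,\ell=Q\big(\Gamma(3t)-\Gamma(t)\big)=Q\,t^{2-N}\big(\Gamma(3)-\Gamma(1)\big).
$$
Then $Q(\Gamma(s)-\Gamma(t))\approx1$. If $N\ge3$, this gives $t\approx\rho^{N/(N-2)}$ and $\ell\approx1$. If $N=2$, it gives $\log(s/t)\approx\rho^{-2}$, while $\ell\approx\rho^2$. In both cases
\begin{equation}\label{orders}
\frac ts\to0,\qquad\frac s\ell\to0,\qquad\frac{t^2}{\ell^{1+\gamma}}\to0,\qquad\frac{Q\,\ell^\gamma}{|B_s|}\to\infty .
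\end{equation}

Let $u_1=u_0+p\le u_0$. In $B_s$ we have $u_0=u_0(0)+o(\ell)$. Also $p(3t)-p(t)=(10+o(1))\ell$ and $p(3t)\le0$. Hence, for small $\rho$,
\begin{equation}\label{u1}
u_1=o(\ell)\ \text{ on }\partial B_t,\qquad u_1\ge9\ell\ \text{ in }B_s\setminus B_{3t},\qquad u_0\ge9\ell\ \text{ in }B_s .
\end{equation}

\emph{Step 3: inserting the block.} Let $V$ be given by Lemma \ref{block} with $\eps=2g(0)t^2\ell^{-1-\gamma}$, which tends to zero. The function $u_2(x)=\ell V(x/t)$ satisfies $\Delta u_2\ge2g(0)h(u_2)$. Define
$$
\tilde u=u_2\ \text{ in }B_t,\qquad \tilde u=M_{\ell/8}(u_1,u_2)\ \text{ in }B_{3t}\setminus B_t,\qquad \tilde u=u_1\ \text{ in }B_\rho\setminus B_{3t}.
$$
We do this in each ball, and set $\tilde u=u_0$ elsewhere. In $B_{3t}\setminus B_t$ we have $\ell/4\le u_2\le8\ell$. By \eqref{u1}, $\tilde u=u_2$ near $\partial B_t$ and $\tilde u=u_1$ near $\partial B_{3t}$. So $\tilde u\in C^1(D)$ and $\Delta\tilde u\in L^1(D)$. Again by \eqref{u1}, $\tilde u\le u_0$.

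Let us check the sign of $R_{\tilde u}$ for small $\rho$.
\begin{itemize}
\item In $B_\rho\setminus B_s$ we have $\tilde u=u_0+o(1)$, so $R_{\tilde u}\ge2\lambda-\lambda-o(1)>0$.
\item In $B_s\setminus B_t$ we have $\tilde u\ge\ell/4$, so $\Delta u_1\ge Q/|B_s|>gh(\tilde u)$ by \eqref{orders}. In $B_{3t}\setminus B_t$ we also have $\Delta u_2>gh(u_2)\ge gh(\tilde u)$. Thus $R_{\tilde u}>0$ in $B_s\setminus B_t$.
\item In $B_t$ we have $g<2g(0)$, so the defect is positive where $u_2>0$. It vanishes a.e. where $u_2=0$.
\end{itemize}
Hence $\tilde u\in\cS$. The balls $B_s(x_i)$ have total measure $O((s/\rho)^N)$, which tends to zero, so (1) holds. Since $\eps\int_{B_{1/2}}h(V)\ge c_0$, we have $\inf V\le C\eps^{1/\gamma}$, and (3) follows.

\emph{Step 4: the gain.} For small $\rho$,
$$
\int_{B_t}gh(\tilde u)\ge\frac{g(0)}2\,\ell^{-\gamma}t^N\,\frac{c_0}\eps=\frac{c_0}4\,\ell\,t^{N-2}=c(N,\gamma)\,Q,
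$$
whereas $\int_{B_t}gh(u_0)=O(t^N)=o(Q)$. Outside $B_t$ we have $h(\tilde u)\ge h(u_0)$. We sum over the balls and use \eqref{u0} and \eqref{pack}. If $\theta=\theta(N,\gamma)\le\frac14$ is small enough, we obtain for small $\rho$
$$
\int_Dg\big(h(\tilde u)-h(u)\big)\ge\theta\mathcal R,\qquad\int_Dg\big(h(\tilde u)-h(u)\big)^-\le\frac12\mathcal R .
$$
The function $\Delta(\tilde u-u)=R_{\tilde u}-R_u+g(h(\tilde u)-h(u))$ has integral zero, because $\tilde u-u$ has compact support. This gives the first inequality in (2). Its negative part has integral at most $\frac32\mathcal R$, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
We may assume $\eta<1$. Let $(B^*_k)$ be a sequence in which every ball contained in $D$ with rational centre and radius occurs infinitely often. Starting from $v_0=v\in\cS$, let $v_{k+1}$ be obtained from $v_k$ by Lemma \ref{step}, with parameter $\eta_k=2^{-k-2}\eta$ and ball $B^*_k$.

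Since $v_{k+1}\le(1+\eta_k)v_k$, the sequence converges pointwise to a function $u$, and $u\le(1+\eta)v_k$ for all $k$. As the $v_k$ are continuous, (c) follows from (3). By (1) and the Borel--Cantelli lemma, at almost every $x$ we have $v_{k+1}(x)\ge(1-\eta_k)v_k(x)$ for all large $k$. At such a point either $u(x)>0$, or $v_k(x)=0$ for all large $k$. Hence $h(v_k)\to h(u)$ a.e., and (a) follows from (1).

By (2), $\int R_{v_k}$ and $\int|\Delta(v_{k+1}-v_k)|$ decay geometrically. So the Laplacians of the functions $w_k=v_k-v\in C^1_c(D)$ converge in $L^1(\rn)$, and so do the functions $w_k=\Gamma*\Delta w_k$ themselves. This gives the first part of (d). Moreover $gh(v_k)=\Delta v_k-R_{v_k}\to\Delta u$ in $L^1(D)$, which gives (b). Finally, if $v$ is bounded, then
$$
\int_D|\nabla(v_{k+1}-v_k)|^2\le2\|v\|_{L^\infty}\int_D|\Delta(v_{k+1}-v_k)|,
$$
so that $w_k$ converges in $H^1_0(D)$.
\end{proof}

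\section{Uniqueness and nonuniqueness for the Dirichlet problem}\label{s6}

Let $\mu$ and $S$ be as in Theorem \ref{main}. We begin with the existence of a positive solution, which holds for every $\gamma$. For $g=0$ it is known \cite{op,kl}, and we include the short argument in the form we need.

\begin{lemma}\label{exist}
Let $\gamma>0$. Problem \eqref{P} with $g=0$ has a positive superharmonic solution $u_0$. There is $\delta>0$ such that, if $g$ vanishes outside $S$ and $\|g\|_{L^m}\le\delta$, then \eqref{P} has a solution with $\frac12u_0\le u\le u_0$.
\end{lemma}

\begin{proof}
Let $\sigma\ge0$ be diffuse with $G\sigma\not\equiv\infty$, and let $\Phi(x,s)$ be bounded, Borel in $x$ and continuous in $s$. Then the equation $u=G[\Phi(\cdot,u)\sigma]$ has a solution. Indeed, if $\vartheta_n\to\vartheta$ weakly$^*$ in $L^\infty(\sigma)$, then $G[\vartheta_n\sigma]\to G[\vartheta\sigma]$ wherever $G\sigma<\infty$, and hence $\sigma$-a.e. So the map $\vartheta\mapsto\Phi(\cdot,G[\vartheta\sigma])$ is weakly$^*$ continuous on closed balls of $L^\infty(\sigma)$, which are compact and metrizable. The Schauder--Tychonoff theorem gives a fixed point.

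In particular we can solve $u_n=G[(u_n^++\frac1n)^{-\gamma}\mu]$ for $n\ge1$. By Lemma \ref{cp},
$$
0<u_n\le u_{n+1}\le t+t^{-\gamma}G\mu\qquad\text{for every }t>0 .
$$
The limit $u_0$ is superharmonic, and $-\Delta u_0=u_0^{-\gamma}\mu$ by dominated convergence. Its greatest harmonic minorant is at most $t$ for every $t>0$. Hence $u_0=G[u_0^{-\gamma}\mu]$.

Next, taking $\sigma=u_0^{-\gamma}(\mu+g)$, we solve $u=G[\max(u,\frac12u_0)^{-\gamma}(\mu-g)]$. Lemma \ref{cp} gives $u\le u_0$. It follows that $u\ge u_0-z$, where $z=G[(\frac12u_0)^{-\gamma}g]$. Since $\inf_Su_0>0$ and $m>N/2$, we have $z\le C\|g\|_{L^m}$. For small $\delta$ we thus have $z<\frac12u_0$ on $S$, and then $z\le\frac12u_0$ in $\Omega$ by Lemma \ref{cp}. So $u\ge\frac12u_0$, and $u$ solves \eqref{P}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Proof of (i).} In view of Lemma \ref{exist}, only uniqueness has to be shown. We first claim that there are $c,\delta>0$ such that every solution with $\|g\|_{L^m}\le\delta$ satisfies $u\ge c$ a.e. on $S$.

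If not, there are solutions $u_j$, corresponding to $g_j\to0$ in $L^m(\Omega)$, with $\essinf_Su_j\to0$. By \eqref{weak} and the connectedness of $\Omega$, $u_j\to0$ in $L^1_{\rm loc}(\Omega)$. Take $0\le\varphi\in\mathcal D(\Omega\setminus S)$ with $\int\varphi\,d\mu>0$. The functions $z_j=T_1(u_j)$ are superharmonic in $\Omega\setminus S$, so
$$
\int\varphi^2|\nabla z_j|^2=\int\varphi^2z_j\,d(-\Delta z_j)+\frac12\int z_j^2\,\Delta(\varphi^2)\le C\int_{\supp\varphi}z_j\longrightarrow0 .
$$
Thus $\varphi z_j\to0$ in $H^1_0(\Omega)$. As $\mu$ is diffuse, along a subsequence $u_j\to0$ $\mu$-a.e. on $\{\varphi>0\}$. Since $u_j>0$ $\mu$-a.e., Fatou's lemma gives $\int\varphi\,h(u_j)\,d\mu\to\infty$. But this integral equals $-\int u_j\Delta\varphi$, which tends to $0$. The claim is proved.

Let now $u$ and $v$ be two solutions. Put $w=u-v$ and $F=g\,(h(v)-h(u))^+$. By the claim, $F\le Cg\min(1,w^+)$. On $\{w\ge0\}$ we have $-\Delta w\le F$, because $h$ is decreasing on $(0,\infty)$. Lemma \ref{cp}, applied to $w-GF$, gives $w\le GF$. So $w^+$ is bounded, and
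$$
\|w^+\|_{L^\infty}\le C\|F\|_{L^m}\le C\|g\|_{L^m}\|w^+\|_{L^\infty}.
$$
After decreasing $\delta$ we get $u\le v$, and by symmetry $u=v$.

\emph{Proof of (iii).} Let $D=\{g>0\}$. For small $\lambda$, let $v$ be the solution with datum $\mu-2\lambda g$ given by Lemma \ref{exist}. In $D$ the function $\Delta v=2\lambda gv^{-\gamma}$ is bounded and larger than $\lambda gv^{-\gamma}$. So $v\in C^1(D)$, and Theorem \ref{wild} applies with coefficient $\lambda g$. Extend the resulting function $u$ by $v$ outside $D$. Then $w=u-v$ has compact support in $\Omega$, so $w=G[-\Delta w]$. Moreover $u=v$ $\mu$-a.e., because $\mu(\overline D)=0$. By (b) and (d),
$$
u=G[h(v)(\mu-2\lambda g)]-G[\lambda gh(u)-2\lambda gh(v)]=G[h(u)(\mu-\lambda g)] .
$$
These solutions differ from $v$ by (c), and converge to $v$ in measure as $\eta\to0$ by (a). Hence there are infinitely many of them.

\emph{Proof of (ii).} Let $D$ be a ball with $\overline D\subset S$ and $\mu(\overline D)=0$. For small $\lambda$, let $v$ be the solution with datum $\mu-\lambda\chi_D$ given by Lemma \ref{exist}. Put $\bar\gamma=\gamma m'$, so that $\bar\gamma\ge\gamma$ and $\bar\gamma\ge\gamma_N$. Since $\inf_Dv>0$, there is $\bar\lambda\in(0,\lambda)$ such that $\Delta v=\lambda v^{-\gamma}>\bar\lambda v^{-\bar\gamma}$ in $D$. Theorem \ref{wild}, with exponent $\bar\gamma$ and coefficient $\bar\lambda$, gives a function $u$ such that, in $D$,
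$$
\Delta u=\bar\lambda\,u^{-\bar\gamma}\chi_{\{u>0\}}=gh(u),\qquad\text{where}\quad g=\bar\lambda\,u^{\gamma-\bar\gamma}\chi_{D\cap\{u>0\}} .
$$
If $m=\infty$, then $g\le\lambda$. If $m<\infty$, then $m(\bar\gamma-\gamma)=\bar\gamma$, and by (d)
$$
\int_Dg^m=\bar\lambda^{m-1}\int_D\Delta u=\bar\lambda^{m-1}\int_D\Delta v\le C\lambda^m .
$$
In both cases $\|g\|_{L^m}\le C\lambda$, with $C$ independent of $\lambda$. As in the proof of (iii), $u$ extended by $v$ solves \eqref{P}, and by (c) it violates \eqref{lower}. For small $\lambda$, Lemma \ref{exist} provides a second solution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ap} H. W. Alt, D. Phillips, \emph{A free boundary problem for semilinear elliptic equations}, J. Reine Angew. Math. 368 (1986), 63--107.

\bibitem{ag} D. H. Armitage, S. J. Gardiner, \emph{Classical potential theory}, Springer, London, 2001.

\bibitem{bj} M. Badger, R. Jain, \emph{Universal dimension drop for harmonic measure}, preprint, arXiv:2612.15393.

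\bibitem{bo} L. Boccardo, L. Orsina, \emph{Semilinear elliptic equations with singular nonlinearities}, Calc. Var. Partial Differential Equations 37 (2010), 363--380.

\bibitem{bou} J. Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987), 477--483.

\bibitem{bp} H. Brezis, A. C. Ponce, \emph{Kato's inequality when $\Delta u$ is a measure}, C. R. Math. Acad. Sci. Paris 338 (2004), 599--604.

\bibitem{cm} D. Cioranescu, F. Murat, \emph{A strange term coming from nowhere}, in Topics in the mathematical modelling of composite materials, Birkh\"auser, Boston, 1997, 45--93.

\bibitem{crt} M. G. Crandall, P. H. Rabinowitz, L. Tartar, \emph{On a Dirichlet problem with a singular nonlinearity}, Comm. Partial Differential Equations 2 (1977), 193--222.

\bibitem{dm} J. D\'avila, M. Montenegro, \emph{Positive versus free boundary solutions to a singular elliptic equation}, J. Anal. Math. 90 (2003), 303--335.

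\bibitem{dww} J. D\'avila, K. Wang, J. Wei, \emph{Qualitative analysis of rupture solutions for a MEMS problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 221--242.

\bibitem{ddo} L. M. De Cave, R. Durastanti, F. Oliva, \emph{Existence and uniqueness results for possibly singular nonlinear elliptic equations with measure data}, NoDEA 25 (2018); arXiv:1709.06042.

\bibitem{dls} C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009), 1417--1436.

\bibitem{dpp} L. Dupaigne, A. C. Ponce, A. Porretta, \emph{Elliptic equations with vertical asymptotes in the nonlinear term}, J. Anal. Math. 98 (2006), 349--396.

\bibitem{gg} M. Giaquinta, E. Giusti, \emph{Sharp estimates for the derivatives of local minima of variational integrals}, Boll. Un. Mat. Ital. A (6) 3 (1984), 239--248.

\bibitem{giu} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

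\bibitem{gk} T. Godoy, U. Kaufmann, \emph{On Dirichlet problems with singular nonlinearity of indefinite sign}, J. Math. Anal. Appl. 428 (2015); arXiv:1411.5875.

\bibitem{jw} P. W. Jones, T. H. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. 161 (1988), 131--144.

\bibitem{kl} T. Klimsiak, \emph{Semilinear elliptic equations with Dirichlet operator and singular nonlinearities}, J. Funct. Anal. 272 (2017), 929--975.

\bibitem{lm} A. C. Lazer, P. J. McKenna, \emph{On a singular nonlinear elliptic boundary-value problem}, Proc. Amer. Math. Soc. 111 (1991), 721--730.

\bibitem{lvv} J. L. Lewis, G. C. Verchota, A. L. Vogel, \emph{Wolff snowflakes}, Pacific J. Math. 218 (2005), 139--166.

\bibitem{olpe} F. Oliva, F. Petitta, \emph{Finite and infinite energy solutions of singular elliptic problems: existence and uniqueness}, J. Differential Equations 264 (2018), 311--340.

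\bibitem{survey} F. Oliva, F. Petitta, \emph{Singular elliptic PDEs: an extensive overview}, arXiv:2409.00482.

\bibitem{op} L. Orsina, F. Petitta, \emph{A Lazer--McKenna type problem with measures}, Differential Integral Equations 29 (2016), 19--36; arXiv:1506.03669.

\bibitem{ph} D. Phillips, \emph{A minimization problem and the regularity of solutions in the presence of a free boundary}, Indiana Univ. Math. J. 32 (1983), 1--17.

\bibitem{pl} V. A. Pliss, \emph{On a conjecture of Smale}, Differ. Uravn. 8 (1972), 268--282.

\bibitem{ri} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. 175 (1995), 197--226.

\bibitem{wz} W. Wang, Z. Zhang, \emph{Fine structure of rupture set for semilinear elliptic equation with singular nonlinearity}, arXiv:2411.16048.

\bibitem{wo} T. H. Wolff, \emph{Counterexamples with harmonic gradients in $\mathbb R^3$}, in Essays on Fourier analysis in honor of Elias M. Stein, Princeton Univ. Press, 1995, 321--384.

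\end{thebibliography}

\end{document}
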